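\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fb}{\overline{\mathbb{F}}_\ell}
\newcommand{\Zb}{\overline{\mathbb{Z}}_\ell}
\newcommand{\br}{\bar{\rho}}
\newcommand{\rb}{\bar{r}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Rloc}{R^{\mathrm{loc}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
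\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Potentially automorphic lifts]{Potentially automorphic lifts of $G$-irreducible but $\GL_n$-reducible Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fakhruddin, Khare and Patrikis exhibited mod $\ell$ Galois representations that are irreducible in $\SO_{N+1}$, reducible in $\GL_{N+1}$, and have geometric lifts with Zariski-dense image. We show that such representations lift to potentially automorphic compatible systems with monodromy group $\SO_{N+1}$. This holds over the given totally real field, for $\ell>2N+3$, with two auxiliary primes and no condition at $\ell$. For infinitely many examples the lift is automorphic over $\Q$. The main step is a residually reducible automorphy lifting theorem that assumes neither ordinarity nor primitivity.
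\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real field with absolute Galois group $\Gamma_F$, let $G\subset\GL_n$ be a split classical group, and let $\br\colon\Gamma_F\to G(\Fb)$ be continuous. The two known ways of lifting $\br$ to a geometric representation have complementary strengths. Ramakrishna's method, in the form given in \cite{FKP2}, asks only that $\br$ be $G$-irreducible, that is, not valued in a proper parabolic subgroup. Its output is a single $\ell$-adic representation, ramified at an uncontrolled number of new primes. The method of Khare and Wintenberger \cite{KW}, in the form given in \cite{BLGGT}, yields a potentially automorphic compatible system with prescribed ramification, but it needs $\br$ to be $\GL_n$-irreducible.

Fakhruddin, Khare and Patrikis showed in \cite{FKP1} that many representations fall between these two hypotheses. For even $N\ge6$ and $\ell\gg_N0$, their main theorem gives a solvable totally real field $F$ and infinitely many $\br\colon\Gamma_F\to\SO_{N+1}(\Fb)$ that are $\SO_{N+1}$-irreducible, are $\GL_{N+1}$-reducible, and have geometric lifts with Zariski-dense image. They could take $F=\Q$ under a local lifting assumption, which Lin has since proved \cite{Lin}. They left open the problem of making potential automorphy methods work for such representations. That problem is the subject of this paper.

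\begin{defn}
The representation $\br$ is \emph{odd} if, for each complex conjugation $c$, the fixed space of $\br(c)$ in the Lie algebra of $G^{\mathrm{der}}$ has the dimension of the flag variety of $G$.
\end{defn}

Write $F(\br)$ for the field cut out by $\br$. Our main result, proved as Theorem \ref{main}, is the following.

\begin{thm}\label{intro}
Let $N\ge2$ be even and let $\ell>2N+3$ be prime.
\begin{enumerate}
\item Let $F$ be any totally real field and let $\br\colon\Gamma_F\to\SO_{N+1}(\Fb)$ be odd. Assume that $\br|_{\Gamma_{F(\zeta_\ell)}}$ is $\SO_{N+1}$-irreducible and that $\zeta_\ell\notin F(\br)$. Then $\br$ has a Hodge--Tate regular geometric lift $\rho\colon\Gamma_F\to\SO_{N+1}(\Zb)$ such that:
\begin{itemize}
\item $\rho$ is potentially automorphic;
\item $\rho$ lies in a strictly pure compatible system over $F$, every member of which has Zariski-dense image in $\SO_{N+1}$;
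\item away from $\ell$, at most two places ramify in $\rho$ but not in $\br$.
\end{itemize}
\item For $F=\Q$ there are infinitely many non-isomorphic such $\br$ that are $\GL_{N+1}$-reducible and for which $\rho$ comes from a cuspidal automorphic representation of $\GL_{N+1}(\mathbb A_\Q)$.
\end{enumerate}
\end{thm}

Part (1) applies, with $F=\Q$, to the representations used to prove the main theorem of \cite{FKP1}: their images have abelianization killed by $2$, so $\zeta_\ell\notin\Q(\br)$. Theorem \ref{general} is a more precise statement, in which the local components of $\rho$ are prescribed and $G$ may also be $\GSp_n$. We use \cite{Lin} only to supply local lifts at $\ell$ in part (1).

The closest earlier results are the automorphy lifting theorems of Thorne \cite{Th2} and Allen--Newton--Thorne \cite{ANT}, which extend the method of Skinner and Wiles \cite{SW}. They require the lift to be ordinary and the residual representation to be primitive. They are used in \cite{FKP3} to place certain symplectic lifts in compatible systems, under those two hypotheses. Ordinarity is a real restriction here, since $\br$ need not be Borel-valued at $\ell$. For recent work in rank two see \cite{DoT,Th3}. Luo \cite{Luo} lifts arbitrary $\GL_n$-valued representations, but those lifts need not be geometric.

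The proofs in \cite{SW,Th2,ANT} spread automorphy across a Hida family, using a connectedness theorem and patching at one-dimensional primes. In fixed weight the deformation ring is too small for this. We therefore patch twice. The first patching produces a ring of large dimension, and its Taylor--Wiles primes are chosen so that the points with small monodromy lie in codimension two. The second patching takes place at a one-dimensional prime of that ring. The use of Steinberg places to cut down the reducible locus is Thorne's idea, and ultrafilters were used for patching at one-dimensional primes by Pan \cite{Pan}. We also use Taylor's Ihara avoidance \cite{Ta} and Harris's tensor product trick as it appears in \cite{BLGGT}.

Two things are not proved here. In part (1) we do not show that $\rho$ is automorphic over $F$ itself, which would imply an analogue of Serre's conjecture. We also say nothing about the automorphy of lifts that have no Steinberg place.

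\section{Deformation problems from \cite{CHT} and \cite{BLGGT}}

Let $\ell\ge5$ and let $\kappa$ be the $\ell$-adic cyclotomic character. Let $\cO$ be the ring of integers of an $\ell$-adic field, with uniformizer $\varpi$ and residue field $k$. We enlarge $\cO$ freely, so that the irreducible components and constituents that occur are absolutely irreducible. Fix $\iota\colon\overline\Q_\ell\cong\mathbb C$. The terms \emph{automorphic} (which includes cuspidal and regular algebraic), \emph{$\iota$-ordinary}, \emph{potentially diagonalizable} and \emph{strictly pure} are those of \cite{BLGGT}. We use local--global compatibility at all places \cite{Ca}. A local representation away from $\ell$ is \emph{Steinberg} if its monodromy operator is a regular nilpotent. A component of a lifting ring is Steinberg if it contains such a representation.

Let $L$ be an imaginary CM field and let $c\in\Gamma_{L^+}$ be a complex conjugation. Let $\mu\colon\Gamma_{L^+}\to\cO^\times$ be geometric and totally odd. A \emph{polarized} representation with multiplier $\mu$ is a representation $r$ of $\Gamma_L$ with a perfect symmetric pairing satisfying $\langle r(g)x,r(cgc)y\rangle=\mu(g)\langle x,y\rangle$; see \cite[\S2.1]{CHT}. Lifts over CM fields will always be polarized, with fixed multiplier.

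\begin{defn}
A polarized $\rb\colon\Gamma_L\to\GL_m(k)$ with $m\ge2$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] it is an orthogonal sum of pairwise non-isomorphic irreducible representations;
\item[(A2)] its restriction to $\Gamma_{L(\zeta_\ell)}$ is a sum of pairwise non-isomorphic irreducible representations $V_i$, called \emph{blocks}, of dimensions prime to $\ell$;
\item[(A3)] its constituents under the subgroup of $\rb(\Gamma_L)$ generated by elements of $\ell$-power order have dimension at most $e$, where $\ell\ge2(e+1)$;
\item[(A4)] there is $\sigma\in\Gamma_L$ with $\rb(\sigma)$ scalar and $\bar\kappa(\sigma)\ne1$.
\end{itemize}
\end{defn}

By (A1), $\rb$ is Schur in the sense of \cite{CHT}, so it has a universal deformation ring. Any semisimple $r$ over $\overline\Q_\ell$ with $r^c\cong r^\vee\mu$ and reduction $\rb$ gives a point of this ring. Indeed, each constituent of $r$ is conjugate self-dual, with the sign of its residual constituents, and \cite[Lemmas 2.1.5, 2.1.7]{CHT} apply.

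A \emph{problem} $\cS$ consists of the following data.
\begin{itemize}
\item A finite set $S$ of places of $L^+$ that split in $L$, containing the places above $\ell$ and the ramification of $\rb$ and $\mu|_{\Gamma_L}$. We identify each $v\in S$ with a chosen place of $L$ above it.
\item For each $v\in S$, an irreducible component $\cC_v$, reduced and $\cO$-flat. It is a component of the local lifting ring if $v\nmid\ell$, and of a potentially crystalline lifting ring with distinct Hodge--Tate weights if $v\mid\ell$.
\end{itemize}
Let $R_\cS$ be the corresponding deformation ring. For any local deformation conditions $R_v$, the global ring framed at $S$ has a presentation
\begin{equation}\label{pres}
\Big(\widehat{\textstyle\bigotimes}_{v\in S}R_v\Big)[[x_1,\dots,x_a]]/(f_1,\dots,f_{a'}),\quad a'-a=[L^+:\Q]\tbinom m2,
\end{equation}
by \cite[Corollary 2.2.12, Lemma 2.3.4]{CHT} and (A4). It follows that $\dim R_\cS\ge1$. In particular $R_\cS$ has a $\Zb$-point as soon as it is finite over $\cO$.

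\begin{lem}\label{finite}
Let $R$ be $R_\cS$, or a quotient of the deformation ring with fixed multiplier of a $G$-irreducible $\br$, where $G$ is $\SO_n$ with $n$ odd or $\GSp_n$. Then $R$ is finite over $\cO$ if and only if, for all finite $k'/k$, every $k'[[t]]$-point of $R$ gives a representation with finite image.
\end{lem}

\begin{proof}
The ring $R$ is finite exactly when all such points factor through $k$. So we must show that a deformation $r$ over $A=k'[[t]]$ with finite image is trivial. A $G$-irreducible representation has no invariant isotropic subspace, so it satisfies (A1) too.

The characteristic polynomials of $r$ are constant. Hence the constituents of $r[1/t]$ are those of the residual representation. A saturated irreducible sublattice reduces to a summand on which the pairing is perfect, so it splits off orthogonally. By induction $r$ is an orthogonal sum of such lattices. Each is a constant representation, and its pairing is the constant one times an element of $1+tA$. That element is a square.
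\end{proof}

A \emph{base change} will mean passage to a solvable CM extension that is linearly disjoint from the field cut out by $\zeta_\ell$ and the residual representations in use. This preserves admissibility, and finitely many completions can be prescribed \cite[Lemma 4.1.2]{CHT}. We make base changes without comment to ensure that the relevant places split over $L^+$.

When we restrict, twist, induce or tensor a problem, we choose at each place a component containing the image. By Lemma \ref{finite}, finiteness of the new ring implies finiteness of the old one. For representations that remain irreducible, automorphy is unaffected by twists and base changes, and it descends from a cyclic induction \cite[Lemmas 2.2.1, 2.2.2, 2.2.4]{BLGGT}.

\begin{defn}
A component $\cC_w$ with $w\nmid\ell$ is \emph{special} if:
\begin{itemize}
\item $w$ splits completely in $L(\zeta_\ell)$, and $\rb$ is unramified at $w$;
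\item $\rb(\Frob_w)$ is semisimple with $b$ distinct eigenvalues, each of multiplicity $\dim V_i/b$ in every block $V_i$;
\item $\cC_w$ contains a direct sum of unipotently ramified Steinberg lifts of the $b$ eigenspaces.
\end{itemize}
\end{defn}

\begin{rem}\label{irred}
At such a place every lift splits uniquely into lifts of the eigenspaces. On $\cC_w$ the $a$-th summand has semisimplification $\psi_a\otimes(1\oplus\kappa\oplus\dots\oplus\kappa^{m/b-1})$ with $\psi_a$ unramified. Suppose that a semisimple global lift $r$ lies on $\cC_w$ and corresponds at $w$ to a generic representation. Then $r$ is irreducible. Indeed, the $b$ local summands are then Steinberg, hence indecomposable, and any non-zero summand of $r$ meets all of them because its reduction contains a block.
\end{rem}

\begin{lem}\label{induce}
Let $\rb$ be admissible. Let $M/L$ be a cyclic CM extension of degree prime to $\ell$, linearly disjoint from $L(\rb,\zeta_\ell)$. Let $\bar\theta$ be a polarized character of $\Gamma_M$ whose multiplier comes from $L^+$. Suppose that the $\Gal(M/L)$-conjugates of $\bar\theta$
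\begin{itemize}
\item[(i)] are distinct on $\Gamma_{M(\rb,\zeta_\ell)}$, and
\item[(ii)] agree on some $\sigma\in\Gamma_M$ as in \textup{(A4)}.
\end{itemize}
Then $\rb\otimes\Ind\bar\theta$ is admissible, with blocks $V_i\otimes\Ind\bar\theta$.
\end{lem}

\begin{proof}
Mackey's criterion and (i) give (A1) and (A2). The image of $\Ind\bar\theta$ has order prime to $\ell$, which gives (A3). Finally (ii) gives (A4).
\end{proof}

A character $\phi$ of finite order can be prescribed at finitely many places \cite[Lemma 4.1.1]{CHT}. So (i) and (ii) can always be arranged by multiplying $\bar\theta$ by some $\phi/\phi^c$, with $\phi$ prescribed above two auxiliary split primes.

\section{An automorphy lifting theorem}

\begin{thm}\label{alt}
Let $\rb$ be admissible of dimension $m$, and let $\cS$ be a problem with a special component $\cC_w$. Let $r_0$ be an automorphic lift of $\rb$ that is unramified outside $S$ and lies on $\cC_w$. Assume one of the following.
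\begin{itemize}
\item[(a)] $r_0$ lies on $\cC_v$ for all $v\in S$.
\item[(b)] $\ell>m$, and for $v\mid\ell$ both $r_0$ and the points of $\cC_v$ are crystalline and ordinary, with the same Hodge--Tate weights, any two of which differ by at least $2$.
\end{itemize}
Then $R_\cS$ is finite over $\cO$, and its $\Zb$-points are irreducible and automorphic.
\end{thm}

\subsection{Patching}\label{patching}

We make a twist, and then a base change that is split at $w$. We may thus assume that $\mu|_{\Gamma_L}=\kappa^{1-m}$, that $L/L^+$ is unramified at finite places, that $4\mid[L^+:\Q]$, and that $S=S_\ell\sqcup\Sigma\sqcup T\sqcup\{v_1\}$ is as follows.
\begin{itemize}
\item At the places $S_\ell$ above $\ell$, $\rb$ and $\bar\kappa$ are trivial, and $r_0$ and $\cC_v$ are crystalline. In case (a), $R_v$ is the crystalline lifting ring of the given weight. In case (b), $R_v$ is its ordinary quotient, which is irreducible \cite[\S3.4]{Ge}.
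\item $\Sigma$ is the set of places above $w$, and $|\Sigma|\ge2$.
\item At the places of $T$, $\rb$ and $\bar\kappa$ are trivial, and $r_0$ and $\cC_v$ are unipotently ramified. For $v\in\Sigma\cup T$, $R_v$ classifies lifts in which inertia has characteristic polynomial $(X-1)^m$.
\item $\Frob_{v_1}$ is as in (A4), so all lifts at $v_1$ are unramified. Here $R_{v_1}$ is the full lifting ring.
\end{itemize}
Put $\Rloc=\widehat\bigotimes_{v\in S}R_v$. We call a component of $\Spec\Rloc$ special if its factors at $\Sigma$ are.

In case (b) there is a second setting, the \emph{$\chi$-setting}. In it, inertia at $v\in T$ has characteristic polynomial $\prod_i(X-\chi_{v,i})$, for distinct characters $\chi_{v,i}$ of order dividing $\ell$. We need three facts from \cite[Proposition 3.1]{Ta} and \cite[Lemma 3.3]{BLGHT}, applied at $\Sigma$ to each eigenspace. The two rings $\Rloc$ agree modulo $\varpi$. In the $\chi$-setting $R_v$ is irreducible for $v\in T$. In both settings, each component of the special fibre of $\Spec\Rloc$ lies in a unique component of $\Spec\Rloc$. Everything up to Proposition \ref{propA} applies to both settings.

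A \emph{Taylor--Wiles datum} is a finite set $Q$ of places $q\notin S$ that split completely in $L(\zeta_\ell)$, with $\rb(\Frob_q)$ semisimple and non-scalar, together with an eigenvalue $\alpha_q$ of each $\rb(\Frob_q)$. Let $\Delta_q$ be the $\ell$-part of the unit group of the residue field. At $q$ we allow the lifts in which inertia acts by $\delta e+(1-e)$. Here $\delta$ is a character of $\Delta_q$, and $e$ is the idempotent polynomial in Frobenius that lifts the projector onto the $\alpha_q$-eigenspace. The local ring is a power series ring over $\cO[\Delta_q]$ in $m^2$ variables.

Let $R_Q$ be the global ring with these conditions at $Q$ and the conditions $R_v$ at $S$. Let $R_Q^\square$ be its version framed at $S\cup Q$. Let $P_Q\subset R_Q$ be the closed subalgebra generated by coefficients of characteristic polynomials. By \cite[Proposition 3.2]{ANT}, $P_Q$ is the ring of invariants of the finite $2$-group $Z$ of sign changes on the summands in (A1).

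Consider algebraic modular forms of the given weight on the definite unitary group of rank $m$ that is quasi-split at all finite places, localized at $\rb$. We take Iwahori level at $\Sigma\cup T$, with character $\chi$ in the $\chi$-setting, and principal congruence level at $v_1$. At $S_\ell$ we take hyperspecial level in case (a), and the ordinary part at Iwahori level in case (b). By the condition on the weights, the latter forms have crystalline Galois representations.

The base change of an eigenform is an isobaric sum of discrete representations \cite{La}. These are cuspidal, since otherwise some block would be repeated. So its local components are generic. Hence its Galois representation gives a regular point of $\Spec\Rloc[1/\ell]$ \cite[Lemma 1.3.2 and \S1.4]{BLGGT}.

Now impose the parahoric levels and projectors of \cite[\S5]{Th1} at $Q$. By the local results \cite[Propositions 5.9, 5.12]{Th1}, used as in \cite[\S6]{Th1}, we obtain modules $M_Q$ with the following properties. Each $M_Q$ is finite free over $\cO[\Delta_Q]$, where $\Delta_Q=\prod\Delta_q$. For $Q\subset Q'$, the $\Delta_{Q'\setminus Q}$-coinvariants of $M_{Q'}$ are $M_Q$. Every eigenform in $M_Q$ gives a point of $R_Q$, compatibly with $\Delta_Q$. As the Hecke algebra is reduced and $\cO$-flat, $M_Q$ is a $P_Q$-module. The modules $M_Q/\varpi$ in the two settings agree.

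Fix a non-principal ultrafilter on $\mathbb N$; ``almost all'' and limits refer to it. A \emph{system} $\cQ$ is a sequence $(Q_\nu)$ of Taylor--Wiles data, indexed by a fixed finite set of size $|\cQ|$, with $|\Delta_{q_\nu}|\to\infty$ for each index $q$. Choose generators of the $\Delta_{q_\nu}$ and representatives of the universal deformations. The rings $R^\square_{Q_\nu}$ have bounded embedding dimension, and we put
\[
R^\square_\cQ=\varprojlim_j\ \lim_\nu R^\square_{Q_\nu}/\mathfrak m^j,\qquad X_\cQ=\Spec R^\square_\cQ .
\]
This is an algebra over the power series ring $\Lambda_\cQ$ over $\cO$ in the framing variables and the $\delta_q-1$, where $\delta_q$ is the limit of the chosen generators. The relations defining $\cO[\Delta_{q_\nu}]$ tend to $0$, so \eqref{pres} gives
\begin{equation}\label{pres2}
R^\square_\cQ\cong\Rloc[[x_1,\dots,x_h]]/(f_1,\dots,f_{h-d_\cQ}),
\end{equation}
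where $d_\cQ=(m^2+1)|\cQ|-[L^+:\Q]\binom m2$. Put
\[
D_\cQ=\dim\Lambda_\cQ=1+|\cQ|+m^2(|S|+|\cQ|)=\dim\Rloc+d_\cQ.
\]
If $\cQ\subset\cQ'$, we make the choices compatibly. Then $X_\cQ$ is cut out in $X_{\cQ'}$ by the extra variables of $\Lambda_{\cQ'}$.

The framed versions of the $M_{Q_\nu}$ patch to a finite free $\Lambda_\cQ$-module with an action of $(R^\square_\cQ)^Z$. To see the action, write the $R_{Q_\nu}$ as $Z$-equivariant quotients of one power series ring, and recall that taking $Z$-invariants is exact. Let $Y_\cQ\subset X_\cQ$ be the preimage of the support of this module. The support is finite and torsion-free over $\Lambda_\cQ$, and $Z$ is transitive on the fibres above it. So we have:
\begin{itemize}
\item[(Y1)] Every irreducible component of $Y_\cQ$ is finite and surjective over $\Spec\Lambda_\cQ$.
\item[(Y2)] $Y_{\cQ'}\cap X_\cQ=Y_\cQ$ whenever $\cQ\subset\cQ'$.
\item[(Y3)] The $\Zb$-points of $Y_\emptyset$ are those that come from eigenforms. We call them \emph{classical}. By (Y1) and (Y2), each component of $Y_\cQ$ contains one.
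\item[(Y4)] The special fibres of $X_\cQ$ and $Y_\cQ$ are the same in the two settings.
\end{itemize}

\subsection{Good points}

Let $\Gamma^*$ be the ultrapower of $\Gamma_L$. Taking limits extends $\kappa$ and $\rb$ to $\Gamma^*$. Let $x$ be a point of $X_\cQ$ with values in $A=k'[[t]]$. For each $j$, its reduction modulo $t^j$ is a point of $R^\square_{Q_\nu}$ for almost all $\nu$. So $x$ defines a representation $r_x\colon\Gamma^*\to\GL_m(A)$.

Suppose that $\sigma\in\Gamma^*$ has $\kappa(\sigma)=1$, and that $\rb(\sigma)$ is semisimple and non-scalar with an eigenvalue $\alpha$. Let $e_{\sigma,\alpha}\in A[r_x(\sigma)]$ be the idempotent lifting the projector onto the $\alpha$-eigenspace. We call $x$ \emph{good} if these idempotents span $M_m(A[1/t])$.

\begin{lem}\label{smooth}
If $x$ is good, there is a system $\cQ'\supset\cQ$ for which the Jacobian matrix $(\partial f_i/\partial x_j)$ of \eqref{pres2} has full rank $h-d_{\cQ'}$ at $x$.
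\end{lem}

\begin{proof}
Let $W=M_m(A)$ with the adjoint action, and let $W_j=W/t^j$. Let $\Gamma_\nu$ be the Galois group over $L^+$ of the maximal extension of $L$ unramified outside $S\cup Q_\nu$. Put $H_j=\lim_\nu H^1(\Gamma_\nu,W_j(1))$, a finite group. By (A4), $W_1(1)$ has no invariants, so $H_j=H_{j+1}[t^j]$. Hence $H=\varprojlim H_j$ is finite free over $A$, and $H/t^j\to H_j$ is injective with cokernel of bounded length. By \L o\'s's theorem, $H$ embeds in the abstract cohomology group $H^1(\Gamma^*,W(1))$.

Let $\Gamma^0\subset\Gamma^*$ be the subgroup on which $\kappa=1$ and $r_x$ is scalar. The prime-to-$\ell$ part of an element as in (A4) is scalar in every deformation. It is therefore central in $\Gamma^*/\Gamma^0$, and it acts on $W(1)$ by an element of $\mathbb F_\ell^\times$ other than $1$. So $H^1(\Gamma^*/\Gamma^0,W(1))=0$, and any non-zero $\xi\in H$ is non-zero on $\Gamma^0$.

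As $x$ is good, $\tr(e_{\sigma,\alpha}\xi(\gamma))\ne0$ for some $(\sigma,\alpha)$ and some $\gamma\in\Gamma^0$. Replacing $\sigma$ by $\gamma\sigma$ if necessary, which gives the same idempotents, we obtain $\tr(e_{\sigma,\alpha}\xi(\sigma))\ne0$. Thus finitely many of the functionals $\xi\mapsto\tr(e_{\sigma,\alpha}\xi(\sigma))$ separate $H$. Their common kernel on $H_j$ has length bounded independently of $j$.

For each of these $\sigma=(\sigma_\nu)$, choose by \v Cebotarev a new place $q_\nu$ whose Frobenius agrees with $\sigma_\nu$ in a large finite quotient of $\Gamma_\nu$. We take a quotient through which $\kappa\bmod\ell^\nu$ factors, and also, for $j\le\nu$, all lifts to $A/t^j$ and all cocycles in the resulting modules $W_j(1)$. This defines $\cQ'$.

The kernel of the Jacobian matrix modulo $t^j$ is the module of $\Rloc$-derivations $R^\square_{Q'_\nu}\to A/t^j$ at $x$, for almost all $\nu$. The allowed cocycles at each $q\in Q'_\nu$ form a free $A/t^j$-module of rank $m^2+1$. So the Greenberg--Wiles formula shows that this kernel has length $d_{\cQ'}j$ plus the length of the dual Selmer group. A dual Selmer class $\xi$ is unramified at each new place $q$ and satisfies $\tr(e\,\xi(\Frob_q))=0$ there. So the dual Selmer group lies in the common kernel above. The length is therefore $d_{\cQ'}j+O(1)$, which proves the lemma.
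\end{proof}

\begin{rem}\label{flat}
Let $B$ be a finite local $\Rloc$-algebra. The map $B\to B[[x_1,\dots,x_h]]$ is flat with regular fibres, since $B$ is excellent. Where the Jacobian matrix has full rank, the $f_i$ are part of a regular system of parameters in the fibres. So at any point above $x$, the map $B\to B\otimes_{\Rloc}R^\square_{\cQ'}$ is flat with regular fibres, and the $f_i$ form a regular sequence. If $B$ is normal, so is the local ring at that point \cite[\S\S22, 23, 30]{Ma}.
\end{rem}

\begin{lem}\label{good}
There is a system $\cQ_0$ with the following property. Let $\cQ\supset\cQ_0$, and let $Y'$ be a closed subset of the special fibre of $Y_\cQ$ that lies over a special component. If $\dim Y'\ge D_\cQ-2$, then $Y'$ contains a good point.
\end{lem}

\begin{proof}
\emph{Choice of $\cQ_0$.} Put $L'=L(\zeta_\ell)$. Take distinct $w_1,w_2\in\Sigma$. For $s=1,2$, let $u_s\in L'^\times$ generate a power of a prime of $L'$ above $w_s$. These places split completely, so the $\Gal(L'/L^+)$-conjugates of $u_1,u_2$ are multiplicatively independent. By Kummer theory, their Kummer characters map $\Gamma_{L(\rb,\zeta_{\ell^\infty})}$ onto an open subgroup of a power of $\Z_\ell(1)$. Choose $\gamma_s$ in this group on which the character of $u_s$ is non-zero and all the others vanish.

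Let $\Pi$ be the set of pairs $(g,\alpha)$, with $g\in\rb(\Gamma_{L'})$ non-scalar of order prime to $\ell$ and $\alpha$ an eigenvalue of $g$. Lift $g$ to $\sigma_g\in\Gamma_{L'}$ of pro-order prime to $\ell$. Then $\kappa$ and all the Kummer characters are trivial on $\sigma_g$. The system $\cQ_0$ is indexed by $\Pi\times\{1,2\}$. For the index $(g,\alpha,s)$ we take places whose Frobenius elements tend to $\sigma_g\gamma_s$, with the eigenvalue $\alpha$.

Let $x$ be an $A$-point of $Y'$, and let $\delta_{g,\alpha,s}\in1+tA$ be the values at $x$ of the $\delta_q$. Let $\Gamma'\subset\Gamma^*$ be the ultrapower of $\Gamma_{L'}$.

\emph{Reducible points.} Suppose that $\Gamma'$ preserves a direct summand of $A^m$ of rank $m'\ne0,m$, and let $r'$ be the action on it. Its reduction $V'$ is a sum of blocks. Let $\eta\colon\Gamma'\to1+tA$ be the pro-$\ell$ part of $(\det r')^m(\det r_x)^{-m'}$. Note that $1+tA$ is torsion-free.

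We claim that $\eta$ is unramified above $S$. Away from $\ell$ this follows from local class field theory. Above $\ell$, the ring $R_v$ is reduced and flat. So each $r_x\bmod t^j$ is locally a subquotient, killed by $\ell$, of a crystalline lattice with weights in a fixed range. By \cite[Theorem 1.1]{CL}, a ramification group in the upper numbering, with index independent of $j$, acts trivially. Hence $\eta$ has finite conductor. It thus has finite order on inertia, and the claim follows.

At $w_s$, Remark \ref{irred} shows that $r_x$ has semisimplification $\bigoplus_a\psi_a^{m/b}$. By the definition of a special component, $r'$ has semisimplification $\bigoplus_a\psi_a^{m'/b}$. So $\eta$ is trivial on the decomposition groups above $w_s$.

Now apply global reciprocity to $u_s$, modulo each $t^j$ and for almost all $\nu$. Only places above $Q_\nu$ contribute. For the moment assume $\cQ=\cQ_0$. By the choice of $\gamma_s$, the element $u_s$ becomes an arbitrarily high $\ell$-power at all these places, except at the chosen places with index $(g,\alpha,s)$. There its discrete logarithm tends to some $\lambda_{g,\alpha,s}\in\Z_\ell\setminus\{0\}$. We obtain
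\begin{equation}\label{rel}
\prod_{(g,\alpha)\in\Pi}\delta_{g,\alpha,s}^{\ \lambda_{g,\alpha,s}(m\,a'_{g,\alpha}-m'a_{g,\alpha})}=1\qquad(s=1,2).
\end{equation}
Here $a_{g,\alpha}$ and $a'_{g,\alpha}$ are the multiplicities of $\alpha$ in $\rb$ and in $V'$. The exponents are not all zero, because $V'^{\oplus m}$ and $\rb^{\oplus m'}$ have different Brauer characters.

For general $\cQ$, the relations \eqref{rel} acquire an extra factor. It is a product of $\Z_\ell$-powers of the $\delta_q$ with $q\in\cQ\setminus\cQ_0$, and the exponents depend only on $s$ and $V'$. In either case the two relations are independent. So they define a closed subset of codimension two in $\Spec\Lambda_\cQ/\varpi$.

Let $\mathcal B$ be the union of these subsets over the finitely many $V'$, together with the subsets $\delta_{g,\alpha,1}=\delta_{g,\alpha,2}=1$. Then $\dim\mathcal B\le D_\cQ-3$. By (Y1), $Y'$ contains a one-dimensional prime not lying over $\mathcal B$. Normalizing its quotient gives an $A$-point $x$. We show that $x$ is good.

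\emph{The span of the idempotents.} Let $\mathfrak e$ be the $A[1/t]$-span of the $e_{\sigma,\alpha}$. It is stable under $\Gamma^*$. For each $(g,\alpha)\in\Pi$ there is an $s$ with $\delta=\delta_{g,\alpha,s}\neq1$. The corresponding idempotent $e$ lies in $\mathfrak e$, and $\delta e+1-e\in r_x(\Gamma^*)$. Since $\delta,1,\delta^{-1}$ are distinct, $\ad e$ is a polynomial in conjugation by this element, so it preserves $\mathfrak e$. Hence $\mathfrak e$ contains the Lie algebra $\mathfrak h$ generated by the $\Gamma'$-conjugates of these $e$.

By Lemma \ref{lie}, the reduction of $\mathfrak h\cap M_m(A)$ contains $\bigoplus_i\End(V_i)$. Choose an element of $\mathfrak h\cap M_m(A)$ whose reduction is diagonal in a basis adapted to the blocks, with all differences of diagonal entries distinct and non-zero. Diagonalize it over $A$, and decompose $\mathfrak h\cap M_m(A)$ under its adjoint action. We find that $\mathfrak h$ is spanned by matrix units $E_{ab}$, and contains all those with $a,b$ in one block. The set of pairs $(a,b)$ that occur is a transitive relation.

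So if $\mathfrak h\ne M_m(A[1/t])$, it has a proper non-zero invariant subspace. Its invariant subspaces are spanned by unions of blocks of basis vectors, so they are determined by their reductions. The group $\Gamma'$ permutes them and fixes their reductions, so it fixes each of them. Then $x$ lies over $\mathcal B$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{alt}}

Call a component of $\Spec\Rloc$ \emph{classical} if some classical point lies over it.

\begin{prop}\label{propA}
Let $\cC$ be special and classical, and let $\cQ\supset\cQ_0$. Then the preimage of $\cC$ in $X_\cQ$ is contained in $Y_\cQ$.
\end{prop}

\begin{proof}
Let $\Spec B$ be the normalization of $\cC$, and put $\widetilde X_\cQ=\Spec(B\otimes_{\Rloc}R^\square_\cQ)$. The ring $B$ is a complete local domain. By \eqref{pres2}, all components of $\widetilde X_\cQ$ have dimension at least $D=D_\cQ$. By Grothendieck's theorem \cite[XIII, 2.1]{SGA2}, $\widetilde X_\cQ$ is connected in dimension $D-1$.

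Let $U\subset\cC$ be the open set where $\Spec\Rloc[1/\ell]$ is regular. The finite map $\widetilde X_\cQ\to X_\cQ$ is an isomorphism over $U$. Let $X'$ be the union of the irreducible closed subsets of $\widetilde X_\cQ$ of dimension $D$ that map into $Y_\cQ$. Each maps onto a component of $Y_\cQ$, so by (Y3) its generic point lies over $U$. A component of $Y_\cQ$ through a classical point over $\cC$ lifts to such a subset, so $X'$ is non-empty.

Let $X''$ be the union of the components of $\widetilde X_\cQ$ not contained in $X'$, and suppose that it is non-empty. Then $\dim(X'\cap X'')\ge D-1$, and the special fibre of this intersection has dimension at least $D-2$. By Lemma \ref{good}, it contains a point $\tilde x$ above a good point. Choose $\cQ'$ as in Lemma \ref{smooth}. By Remark \ref{flat}, exactly one component $X^+$ of $\widetilde X_{\cQ'}$ passes through $\tilde x$, and it has dimension $D_{\cQ'}$.

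Let $\xi$ be a generic point of $X'$ that specializes to $\tilde x$. Since $\xi$ lies over $U$, a component of $Y_{\cQ'}$ through its image lifts to an irreducible closed subset of $\widetilde X_{\cQ'}$ of dimension $D_{\cQ'}$ containing $\xi$. This subset contains $\tilde x$, so it is $X^+$. Thus $X^+$ maps into $Y_{\cQ'}$.

Every component of $\widetilde X_\cQ$ through $\tilde x$ lies in $X^+$, and so maps into $Y_\cQ$ by (Y2). It then has dimension $D$ and lies in $X'$. This contradicts $\tilde x\in X''$.
\end{proof}

By (Y2), the conclusion also holds for $\cQ=\emptyset$. If the component $\prod_v\cC_v$ is classical, it follows that $R_\cS$ is finite and that its $\Zb$-points are classical. They are irreducible by Remark \ref{irred}, hence automorphic. This proves case (a).

In case (b), let $\cC$ be a special component in one of the two settings, and let $\cC'$ be one in the other. Suppose that their special fibres share a component $\overline\cC$. We claim that if $\cC$ is classical, then so is $\cC'$.

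The preimage of $\overline\cC$ in $X_{\cQ_0}$ has dimension at least $D_{\cQ_0}-1$ by \eqref{pres2}, and it lies in $Y_{\cQ_0}$. So it contains a good point $x$. Take $\cQ'$ as in Lemma \ref{smooth}. By flatness at $x$, some point $y\in X_{\cQ'}$ lies over the generic point of $\overline\cC$. By Proposition \ref{propA} and (Y4), $y$ lies in $Y_{\cQ'}$ in both settings. In the setting of $\cC'$, a component of $Y_{\cQ'}$ through $y$ maps into a component of $\Spec\Rloc$ that contains $\overline\cC$. This can only be $\cC'$, and the claim follows from (Y3).

Let $\cC^\chi$ be the component in the $\chi$-setting with factors $\cC_v$ outside $T$. Its special fibre contains that of $\prod_v\cC_v$, and also that of the component through $r_0$. Two applications of the claim show that $\prod_v\cC_v$ is classical. This proves case (b). \qed

\section{Potential automorphy}

\begin{thm}\label{general}
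Let $G$ be $\SO_n$ with $n\ge3$ odd, or $\GSp_n$ with $n$ even, and let $\ell\ge2(n+1)$. Let $F$ be totally real and let $\br\colon\Gamma_F\to G(k)$ be odd. Assume that $\br|_{\Gamma_{F(\zeta_\ell)}}$ is $G$-irreducible and that $\zeta_\ell\notin F(\operatorname{Ad}\br)$. Let $\mu$ be a geometric lift of the multiplier, with $\mu=1$ for $\SO_n$. Let $S$ be a finite set of finite places containing those above $\ell$ and those where $\br$ or $\mu$ ramifies. For $v\in S$ let $\rho_v$ be a $G$-valued local lift with multiplier $\mu$, and assume that:
\begin{itemize}
\item for $v\mid\ell$, $\rho_v$ is potentially diagonalizable in $\GL_n$, with distinct Hodge--Tate weights;
\item for some $w\nmid\ell$, $\rho_w$ is Steinberg.
\end{itemize}
Choose a component through each $\rho_v$ of the $G$-valued lifting ring with multiplier $\mu$, potentially crystalline if $v\mid\ell$. Then $\br$ has a lift $\rho\colon\Gamma_F\to G(\Zb)$ with multiplier $\mu$ that is unramified outside $S$ and lies on these components. Every such $\rho$ is Steinberg at $w$, becomes automorphic over a totally real Galois extension of $F$, and belongs to a strictly pure compatible system.

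If $\br$ has an $\iota$-ordinary automorphic $G$-valued lift with multiplier $\mu$ that is Steinberg somewhere, then every such $\rho$ is automorphic over $F$.
\end{thm}

We first remove the conditions on weight and level from Theorem \ref{alt}.

\begin{lem}\label{hida}
Suppose that an admissible $\rb$ has an $\iota$-ordinary automorphic lift $r_0$ that is Steinberg at some place. Let $C\ge1$. After a base change, $\rb$ has an automorphic lift that is Steinberg at some place, and crystalline and ordinary above $\ell$ with Hodge--Tate weights differing pairwise by more than $C$.
\end{lem}

\begin{proof}
After a twist and a base change, $r_0$ comes from the unitary group of \S\ref{patching}, with Iwahori level above $\ell$ and at the Steinberg place. By Hida theory \cite[\S2]{Ge}, it lies on an irreducible component of the ordinary Hecke algebra that is finite and surjective over a component of weight space. Classical points with Iwahori level above $\ell$ and gaps larger than $C$ are Zariski dense in this component. Their Galois representations are ordinary, and crystalline because of the gaps.

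Let $\tau$ generate tame inertia at the Steinberg place. As $r_0$ is irreducible, the function $\tr(\gamma(\tau-1)^{m-1})$ is non-zero at $r_0$ for some $\gamma\in\Gamma_L$. It is therefore non-zero at one of these classical points. That point is Steinberg, hence irreducible, hence automorphic.
\end{proof}

\begin{prop}\label{pd}
Let $\rb$ be admissible of dimension $m<\ell$, with an $\iota$-ordinary automorphic lift that is Steinberg at some place. Let $\cS$ be a problem whose components above $\ell$ are potentially diagonalizable, and which has a Steinberg component $\cC_w$. Then $R_\cS$ is finite over $\cO$, and its $\Zb$-points are irreducible and automorphic.
\end{prop}

\begin{proof}
We may make base changes, and add places to $S$ with the unramified condition. Lemma \ref{hida} gives an ordinary crystalline automorphic lift $r_0$, Steinberg at a place $w_0$, whose gaps exceed all differences of Hodge--Tate weights in $\cS$. We may assume that $w_0\ne w$, that $r_0$ is unramified outside $S$, and that both Steinberg components are special with $b=1$.

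Apply Theorem \ref{alt}(b) with the special place $w_0$, imposing $\cC_w$ at $w$ and components through $r_0$ elsewhere. This gives an automorphic lift lying on $\cC_w$. Apply it again with the special place $w$. We obtain an automorphic lift $r_1$ that is unramified outside $S$, lies on $\cC_v$ for all $v\nmid\ell$, and is ordinary and crystalline with the weights of $r_0$.

We now follow the proof of \cite[Proposition 4.1.1]{BLGGT}. Choose $M/L$ of degree $m$, split above $S$, and $\bar\theta$ with $\bar\theta\bar\theta^c=1$, as in Lemma \ref{induce}. We also ask that $\bar\theta$ be unramified at the $m$ places above $w$, with distinct values on their Frobenius elements. By \cite[Lemma A.2.5]{BLGGT} and Teichm\"uller twists, $\bar\theta$ has geometric lifts $\theta$ and $\theta_1$, unramified above $w$, such that:
\begin{itemize}
\item $\theta\theta^c=\theta_1\theta_1^c$ is a power of the pro-$\ell$ part of $\kappa$;
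\item $I=\Ind\theta$ has the Hodge--Tate weights of $\cS$;
\item $I_1=\Ind\theta_1$ has the Hodge--Tate weights of $r_1$.
\end{itemize}
The representation $r_1\otimes I$ has distinct Hodge--Tate weights. It lies on a special component at $w$ with $b=m$, and is irreducible by Remark \ref{irred}. It is automorphic by automorphic induction.

After a base change split at $w$, the family $\cC_v\otimes I_1$ and the point $r_1\otimes I$ lie on a common component at every $v$. Away from $\ell$, this holds once $I$ and $I_1$ are unramified. Above $\ell$, we may assume that all four factors have trivial reduction and connect to sums of crystalline characters. Both products then connect to sums of crystalline characters with the same weights \cite[\S1.4]{BLGGT}.

Theorem \ref{alt}(a) now applies to $\cS\otimes I_1$. So $R_\cS$ is finite by Lemma \ref{finite}. For each point $r$ of $R_\cS$, the representation $r\otimes I_1=\Ind(r|_{\Gamma_M}\otimes\theta_1)$ is irreducible and automorphic, and hence so is $r$.
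\end{proof}

\begin{lem}\label{dwork}
Let $\bar s\colon\Gamma_F\to\GSp_{2n}(\Fb)$ be semisimple with multiplier $\bar\kappa^{1-2n}$. There is a totally real Galois extension $F'/F$, linearly disjoint from any given finite extension, over which $\bar s$ has an $\iota$-ordinary automorphic lift with multiplier $\kappa^{1-2n}$ that is Steinberg at some place.
\end{lem}

\begin{proof}
Without the Steinberg place, this is \cite[Theorem 3.1.2]{BLGGT}. The lift constructed there is a fibre of a Dwork family. Its parameter $t\in F'$ comes from Moret-Bailly's theorem \cite[Proposition 3.1.1]{BLGGT}, which allows non-empty Galois-stable open conditions at finitely many places. The condition $v(t)<0$ is imposed there above $\ell$, and it forces the automorphic representation to be Steinberg at $v$ by \cite[Lemma 5.1]{BLGHT}. We impose the same condition above one more rational prime, prime to all the auxiliary data. The rest of that proof is unchanged.
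\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Choose a CM quadratic extension $K/F$, split above $S$ and linearly disjoint from $F(\br,\zeta_\ell)$. Choose a geometric character $\psi$ of $\Gamma_K$ with $\psi\psi^c=\mu^{-1}\kappa^{1-2n}$ \cite[Lemma A.2.5]{BLGGT}. We arrange that $\bar\psi$ and $\bar\psi^c$ satisfy (i) and (ii) of Lemma \ref{induce} relative to $\br$.

Let $(\ ,\ )$ be the form defining $G$. For any $G$-valued lift $\rho$ with multiplier $\mu$, the symmetric pairing $(x,\rho(c)y)$ polarizes $\rho|_{\Gamma_K}\otimes\psi$ with multiplier $\kappa^{1-2n}$. The hypotheses imply that $\rb=\br|_{\Gamma_K}\otimes\bar\psi$ is admissible. We first find an extension over which $\rb$ satisfies the hypothesis of Proposition \ref{pd}.

The representation $\bar s=\Ind_{\Gamma_K}^{\Gamma_F}\rb$ is symplectic with multiplier $\bar\kappa^{1-2n}$ \cite[\S1.1]{BLGGT}. Take $F'$ as in Lemma \ref{dwork}, and a CM quadratic extension $L/F'$, with $L$ linearly disjoint from $K(\br,\bar s,\zeta_\ell)$ over $F$. Put $M=KL$. By Lemma \ref{induce}, $\bar s|_{\Gamma_L}$ is admissible. After a base change, Lemma \ref{hida} gives an ordinary crystalline automorphic lift $s_1$, with gaps at least $2$, lying on a special component at a place $w_1$. We may also assume that the places above $\ell$ and the ramified places split in $M/L$, and that $\rb$ and $\bar\kappa$ are trivial above them.

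By (i) and \v Cebotarev, there is a further place $w_2$, split completely in $M(\zeta_\ell)/L^+$, at which $\bar s(\Frob_{w_2})$ acts on the two induced summands by distinct scalars. The sum of two unipotently ramified Steinberg lifts of these summands defines a special component with $b=2$. Theorem \ref{alt}(b), with the special place $w_1$, gives an automorphic lift $s_2$ on this component that is ordinary and crystalline with the weights of $s_1$.

Consider the following problem for $\rb|_{\Gamma_M}$. At the two places above $w_2$ we take these Steinberg components. Above each $\ell$-adic place of $L$, we divide the diagonal characters of $s_2$ into two sets of $n$, and take the ordinary crystalline components through their sums. Elsewhere we take the unramified condition. Theorem \ref{alt}(b) applies to the induced problem, with the lift $s_2$ and the special place $w_2$. So our problem has a finite ring, and therefore a $\Zb$-point. This point is automorphic because its induction is. It is Steinberg above $w_2$, and it is $\iota$-ordinary because it is crystalline and ordinary \cite[\S2.1]{BLGGT}.

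Let $R$ be the $G$-valued deformation ring with the chosen components. The hypotheses imply that $\mathfrak g^{\mathrm{der}}$ and its Tate dual have no $\Gamma_F$-invariants. As $\br$ is odd and the Hodge types are regular, $\dim R\ge1$ by \cite[Theorem B and \S4.2]{BG}. Restrict to $M$, twist by $\psi$, and apply Proposition \ref{pd}. By Lemma \ref{finite}, $R$ is finite over $\cO$, so it has a $\Zb$-point.

Any $\Zb$-point $\rho$ is irreducible and automorphic over $M$. It is then generic above $w$, and hence Steinberg at $w$. By solvable descent it is automorphic over $F'$, and over every intermediate field $F''$ with $F'/F''$ solvable. All the Galois representations attached to these automorphic representations remain irreducible over $F'$, because of the monodromy above $w$. So the Brauer induction argument in the proof of \cite[Theorem 5.5.1]{BLGGT} places $\rho$ in a strictly pure compatible system.

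Under the last hypothesis of the theorem, Proposition \ref{pd} applies directly with $F'=F$ and $M=K$.
\end{proof}

\section{Main theorem}

\begin{thm}\label{main}
Let $N\ge2$ be even and let $\ell>2N+3$ be prime.
\begin{enumerate}
\item Let $F$ be totally real, and let $\br\colon\Gamma_F\to\SO_{N+1}(\Fb)$ be odd and $\SO_{N+1}$-irreducible on $\Gamma_{F(\zeta_\ell)}$, with $\zeta_\ell\notin F(\br)$. Then $\br$ has a regular geometric potentially automorphic lift $\rho$ with at most two new ramified places away from $\ell$. It lies in a strictly pure compatible system whose members all have Zariski-dense image in $\SO_{N+1}$.
\item For infinitely many $\GL_{N+1}$-reducible such $\br$ with $F=\Q$, the lift $\rho$ is automorphic over $\Q$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We supply the local lifts for Theorem \ref{general}. By \cite[Theorem 1]{Lin}, for odd $\ell$, every mod $\ell$ representation of an $\ell$-adic Galois group into $\mathrm{GO}_{N+1}=\SO_{N+1}\times\mathbb G_m$ has a potentially diagonalizable, potentially crystalline lift of regular Hodge type. For $v\mid\ell$ we project such a lift to $\SO_{N+1}$. Regularity for this group means that the Hodge--Tate weights are distinct. At the other ramified places, lifts exist by \cite[Theorem 1.1]{Bo}.

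Choose two places $w,w'\nmid\ell$ that split completely in $F(\br,\zeta_\ell)$. At $w$, take a non-split extension of $1$ by $\kappa$ with trivial reduction, and compose it with the principal homomorphism $\mathrm{PGL}_2\to\SO_{N+1}$. At $w'$, take $\chi\oplus\chi^{-1}\oplus1^{N-1}$, with $\chi$ ramified of order $\ell$. Theorem \ref{general} gives $\rho$ and its compatible system. It remains to compute the monodromy groups.

Each member of the system is irreducible and self-dual, of odd dimension and trivial determinant. So its monodromy group is a reductive subgroup of $\SO_{N+1}$. Local--global compatibility above $w$ shows that its Lie algebra contains a regular nilpotent. The only proper subgroups of this kind are the principal $\mathrm{PGL}_2$ when $N\ge4$, and $G_2$ when $N=6$ \cite[11.6]{Ka}.

The inertial type is constant on components. So the image of $\rho$ contains an element with eigenvalues $\zeta_\ell,\zeta_\ell^{-1},1,\dots,1$. These eigenvalues do not form a geometric progression if $N\ge4$, and they are not of the form $1,x^{\pm1},y^{\pm1},(xy)^{\pm1}$. Hence $\rho$ has Zariski-dense image. By Serre's theorem, the rank of the monodromy group is constant in a compatible system. Both proper subgroups have rank less than $N/2$, so every member has Zariski-dense image.

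(2) Let $E$ be an imaginary quadratic field in which $\ell$ splits. Let $f_0$ be a weight two newform of level prime to $\ell$ with complex multiplication by $E$, and write its residual representation as $\Ind\bar\chi$. Let $\br$ be the composite of $\Ind\bar\chi$ with $\Sym^N\otimes\det^{-N/2}$. Put $\eta=\bar\chi/\bar\chi^c$, and let $\delta_E$ be the quadratic character of $E$. Then
\[
\br\cong\delta_E^{N/2}\oplus\bigoplus_{j=1}^{N/2}\Ind_{\Gamma_E}^{\Gamma_\Q}\eta^j .
\]
This representation is $\GL_{N+1}$-reducible. It is odd because $\tr\br(c)=\pm1$. Its image is dihedral, so $\zeta_\ell\notin\Q(\br)$.

The character $\eta$ has order $\ell-1$ on inertia above $\ell$. As a dihedral group has abelianization killed by $2$, the order of $\eta$ on $\Gamma_{E(\zeta_\ell)}$ is at least $(\ell-1)/2>N$. So the orthogonal summands above remain irreducible and distinct over $\Q(\zeta_\ell)$, and $\br$ is $\SO_{N+1}$-irreducible there. At $\ell$, the form $f_0$ supplies a lift that is a sum of crystalline characters with distinct weights.

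Take a prime $q$, not dividing the level, whose Frobenius in $\Q(\Ind\bar\chi,\zeta_\ell)$ is complex conjugation. Level raising \cite{DT} gives a weight two newform $f$ of level prime to $\ell$ that is congruent to $f_0$ and Steinberg at $q$. It is ordinary, since its residual representation is reducible at $\ell$. By \cite{NT}, $\Sym^Nf$ is cuspidal automorphic. Its twist gives an $\iota$-ordinary automorphic lift of $\br$ that is Steinberg at $q$. So the last assertion of Theorem \ref{general} applies to the lift constructed in (1). Finally $\br$ determines $E$, and there are infinitely many choices of $E$.
\end{proof}

\appendix

\section{The Lie algebra generated by eigenspace projectors}

For irreducible representations, the next lemma follows from the adequacy theorem of Guralnick, Herzig, Taylor and Thorne. We need it for sums.

\begin{lem}\label{lie}
Let $\Delta$ be a finite group. Let $V=\bigoplus V_i$ be a sum of pairwise non-isomorphic irreducible $\Fb[\Delta]$-modules of dimensions prime to $\ell$. Let $\Delta^0$ be the subgroup generated by elements of $\ell$-power order. Suppose that the constituents of $V$ under $\Delta^0$ have dimension at most $e$, where $\ell\ge2(e+1)$. Then the projectors onto the eigenspaces in $V$ of elements of order prime to $\ell$ generate $\bigoplus\End(V_i)$ as a Lie algebra.
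\end{lem}

\begin{proof}
Let $\mathfrak u$ be the Lie algebra that they generate. It is $\Delta$-stable and contains every element of $\Delta$ of order prime to $\ell$. By \cite[Theorem 9]{GHTT}, it surjects onto each $\End(V_i)$. By independence of characters, the traces on the $V_i$ are independent functionals on $\mathfrak u$. So it suffices to show that $\mathfrak u$ surjects onto the product of the simple Lie algebras $\mathfrak{pgl}(V_i)$ with $\dim V_i\ge2$.

Suppose that it does not. By Goursat's lemma, for some $i\ne j$ its image in $\mathfrak{pgl}(V_i)\times\mathfrak{pgl}(V_j)$ is the graph of a $\Delta$-equivariant isomorphism. Put $U=V_i$ and $d=\dim U$. In suitable bases, the isomorphism is $X\mapsto X$, or else $X\mapsto-{}^tX$ with $d\ge3$ \cite{St}. By Serre's theorem \cite{Se}, $U\otimes U$ and $\End U$ are semisimple under $\Delta^0$, and hence under $\Delta$. So each one-dimensional character occurs at most once in each of them. Below, $g$ has order prime to $\ell$, and brackets denote Brauer characters.

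In the first case $V_j=U\otimes\chi$ for a character $\chi\ne1$, and $(\chi(g)-1)g$ is scalar on $U$. So $g$ is scalar on $U$ whenever $\chi(g)\ne1$. Thus $d^2-[\End U]$ is unchanged on multiplication by $[\chi]$. But it contains the trivial character with coefficient $d^2-1>0$, and $\chi$ with coefficient at most $0$. This is a contradiction.

In the second case $V_j=U^\vee\otimes\chi$, and $g+\chi(g)g^{-1}$ is scalar on $U$. Equivalently, any two distinct eigenvalues of $g$ on $U$ have product $\chi(g)$. So the same relation holds for the Teichm\"uller lifts of the eigenvalues. Multiplying it by $g$ and taking traces gives
\[
d\big([\Sym^2U]-[{\textstyle\bigwedge^2}U]+d[\chi]\big)=[U\otimes U]+[\chi\otimes\End U],
\]
that is,
\[
(d-1)[\Sym^2U]+d^2[\chi]=(d+1)[{\textstyle\bigwedge^2}U]+[\chi\otimes\End U].
\]
Comparing multiplicities of $\chi$ gives $d^2\le d+2$, which is false for $d\ge3$.
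\end{proof}

\end{document}
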